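\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\av}[1]{\langle #1\rangle}

\title{\bf Mean-field critical behaviour of the Ising model\\ on nonamenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the ferromagnetic Ising model has mean-field critical exponents on every nonamenable transitive graph, unimodular or not. We determine the magnetization up to constant factors in a full neighbourhood of the critical point, and show that the critical two-point function is a bounded operator on $\ell^2$. We also prove that the plus measure on any such graph is H\"older continuous in the inverse temperature and the non-negative field, and that the phase transition is continuous on every transitive graph whose volume growth is at least nine-dimensional.
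\end{abstract}

\tableofcontents

\section{Introduction}

The Ising model on an infinite transitive graph acquires a spontaneous magnetization when the inverse temperature exceeds a critical value $\beta_c$. One would like to know whether this happens continuously and, if so, at what rate. Nonamenable graphs should behave like lattices of infinite dimension, so the rate is expected to be that of the Curie--Weiss model.

Hutchcroft \cite{Hut} proved continuity on every \emph{unimodular} nonamenable transitive graph. He bounded the magnetization by $C(|h|+(\beta-\beta_c)_+)^\delta$ for a small exponent $\delta>0$ depending on the graph. He also recorded the conjecture that the true exponents are $1/3$ in the field and $1/2$ in the temperature, and asked for the unimodularity hypothesis to be removed \cite[Remark 1.8 and Problem 5.9]{Hut}. We prove the conjecture, without that hypothesis.

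\begin{theorem}\label{thm:simple}
Let $G$ be a connected, locally finite, transitive, nonamenable graph. As $\eps,h\downarrow0$, the magnetization and susceptibility of the Ising model on $G$ satisfy
\[
m^+(\beta_c,h)\asymp h^{1/3},\qquad m^+(\beta_c+\eps,0)\asymp\eps^{1/2},\qquad \chi(\beta_c-\eps)\asymp\eps^{-1}.
\]
In particular, there is a unique Gibbs measure at $\beta_c$.
\end{theorem}

\subsection{Definitions and statement of results}

As in \cite{Hut}, we allow long-range interactions. A \textbf{weighted graph} $G=(V,E,J)$ is a countable simple graph with couplings $J_e>0$ that are summable at each vertex. We regard $J$ as a symmetric matrix. We always take $G$ to be infinite, connected and \textbf{transitive}, meaning that the automorphisms preserving $J$ act transitively on $V$. Fix $o\in V$ and put $|J|=\sum_xJ_{ox}$. The graph is \textbf{nonamenable} if
\[
\kappa:=\inf\Big\{\frac1{|A|}\sum_{e\in\partial_EA}J_e:\ A\subset V\text{ finite and nonempty}\Big\}>0.
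\]
Equivalently, $\|J\|<|J|$, where $\|\cdot\|$ is the operator norm on $\ell^2(V)$; see \cite[Chapter 6]{LP}.

Write $\sigma_A=\prod_{x\in A}\sigma_x$, and identify an edge with its pair of endpoints. For finite $\Lambda\subset V$, the \textbf{free Ising measure} $\av{\cdot}_{\Lambda,\beta,h}$ gives $\sigma\in\{-1,1\}^\Lambda$ a weight proportional to
\[
\exp\Big[\beta\sum_{e\subset\Lambda}J_e\sigma_e+h\sum_{x\in\Lambda}\sigma_x\Big].
\]
(Our $h$ is the $\beta h$ of \cite{Hut}.) For $\beta,h\ge0$, let $\av{\cdot}_{\beta,h}$ and $\av{\cdot}^+_{\beta,h}$ be the infinite-volume limits with free and plus boundary conditions. Set
\begin{gather*}
m^+(\beta,h)=\av{\sigma_o}^+_{\beta,h},\qquad \beta_c=\inf\{\beta:m^+(\beta,0)>0\},\\
T_\beta(x,y)=\av{\sigma_x\sigma_y}_{\beta,0},\qquad \chi(\beta)=\sum_xT_\beta(o,x).
\end{gather*}
The Gibbs measure at $(\beta,0)$ is unique if and only if $m^+(\beta,0)=0$. Constants, including those implicit in $\asymp$, depend only on $G$ unless we say otherwise.

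Theorem~\ref{thm:simple} is contained in the next two results.

\begin{theorem}\label{thm:main}
Let $G$ be a nonamenable transitive weighted graph. Then
\[
m^+(\beta,h)\asymp(\beta-\beta_c)_+^{1/2}+\frac{h}{(\beta_c-\beta)_++h^{2/3}}
\]
for $0\le\beta\le\beta_c+1$ and $0\le h\le1$, where the fraction is read as $0$ when $h=0$.
\end{theorem}

\begin{theorem}\label{thm:L2}
Let $G$ be a nonamenable transitive weighted graph. Then
\begin{equation}\label{eq:gamma}
\frac1{|J|(\beta_c-\beta)}\le\chi(\beta)\le\frac1{\kappa(\beta_c-\beta)}\qquad\text{for all }0\le\beta<\beta_c,
\end{equation}
and $\|T_\beta\|<\infty$ for some $\beta>\beta_c$. In particular the bubble condition $\sum_xT_{\beta_c}(o,x)^2<\infty$ holds.
\end{theorem}

When $\beta>\beta_c$ and $\|T_\beta\|<\infty$, the free two-point function tends to zero at infinity, while the plus two-point function is at least $m^+(\beta,0)^2$. Thus every nonamenable transitive graph has an interval of temperatures in which the free measure is not a mixture of the plus and minus measures.

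We next extend the H\"older continuity theorem \cite[Theorem 1.4]{Hut} to nonunimodular graphs, with an explicit exponent.

\begin{theorem}\label{thm:holder}
Let $G$ be a nonamenable transitive weighted graph and let $\alpha=\kappa/|J|$. There is a constant $C$ such that for all finite $A\subset V$ and all $\beta,\beta',h,h'\ge0$,
\[
\big|\av{\sigma_A}^+_{\beta,h}-\av{\sigma_A}^+_{\beta',h'}\big|\le C|A|\big(|\beta-\beta'|+|h-h'|\big)^{\alpha/10}.
\]
\end{theorem}

Our methods also apply to most amenable graphs. Write $B(x,r)$ for a ball in the graph metric.

\begin{theorem}\label{thm:growth}
Let $G$ be a locally finite transitive weighted graph. If there is $c>0$ with $|B(o,r)|\ge cr^9$ for all $r\ge1$, then $m^+(\beta_c,0)=0$.
\end{theorem}

Here $\beta_c<\infty$ by \cite{DGRSY}. By the theorems of Gromov and Trofimov, the hypothesis excludes only graphs of polynomial growth of dimension at most eight. It holds for every group of intermediate growth.

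\subsection{Overview of previous work}

On $\mathbb Z^d$, Aizenman \cite{Aiz} and Aizenman and Fern\'andez \cite{AF} derived mean-field exponents from the bubble condition, which reflection positivity supplies for $d>4$. On nonamenable graphs, mean-field behaviour was obtained under perturbative hypotheses by Wu \cite{Wu} and Schonmann \cite{Sch}, and for products of trees by Hutchcroft \cite{HutTrees}. To our knowledge, \cite{Hut} is the strongest previous result for general nonamenable graphs.

For amenable graphs, Aizenman, Duminil-Copin and Sidoravicius \cite{ADS} reduced continuity to the absence of long-range order in the critical free measure. This was verified under exponential growth by Raoufi \cite{Rao}, and under a stretched-exponential bound on return probabilities in \cite[Section 5.5]{Hut}.

More is known for Bernoulli percolation. Hutchcroft proved $\ell^2$ boundedness at criticality for nonunimodular and for hyperbolic graphs \cite{HutNonuni,HutHyp}. Two recent manuscripts of OpenAI prove it for all nonamenable quasi-transitive graphs \cite{OAI1}, and prove continuity whenever $p_c<1$ \cite{OAI2}. These arguments rely on the independence of the edges.

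We borrow two ideas from this literature. The first, from \cite{HutHyp}, is to combine the upper bound in \eqref{eq:gamma} with the estimate $\|T_\beta\|=o(\chi(\beta))$. The second, from \cite{OAI1}, is to separate the $\ell^1$ and $\ell^2$ norms using pivotal \emph{corridors} shaped like loop-erased random walks. Our implementation is different, and we use no result of \cite{OAI1,OAI2}.

\subsection{Overview of the proof}

Our starting point is the classical inequality
\[
|T(x,u)T(v,y)-T(x,v)T(u,y)|\le\av{\sigma_x\sigma_y;\sigma_u\sigma_v}.
\]
It belongs to the family of inequalities of Ginibre and Lebowitz \cite{Gin,Leb} that Lebowitz and Pfister \cite{LePf} used to study surface tension. Summed over $y$, it bounds the \emph{spatial gradient} of $T$ by its \emph{temperature derivative}. The isoperimetric inequality then gives \eqref{eq:gamma} in a few lines.

A companion inequality shows that two current clusters started at the ends of a long random walk rarely meet, with no diagrammatic hypothesis. We can therefore join two clusters by a corridor. It follows that almost all of $\chi$ comes from clusters with many corridors, and these contribute little to $\|T\|$. This proves Theorem~\ref{thm:L2} in Section~\ref{sec:two}.

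In Section~\ref{sec:mag} we show that a field suppresses such clusters at a rate proportional to the square of the magnetization, which yields Theorem~\ref{thm:main}. The same gradient inequality is behind Theorems~\ref{thm:holder} and~\ref{thm:growth}.

\section{Background}

\subsection{Correlation inequalities and random currents}

In this subsection we consider a ferromagnetic model on a finite set $\Lambda$. Write $T$ for its two-point function in zero field. In a non-negative field, write $m_x=\av{\sigma_x}$ and $S(x,y)=\av{\sigma_x;\sigma_y}$, where the semicolon denotes covariance.

We use the Griffiths and FKG inequalities freely; see \cite{DC}. The GHS inequality \cite{GHS} states that $m_x$ is concave along any ray of increasing non-negative fields, and that
\begin{equation}\label{eq:GHS}
\av{\sigma_x;\sigma_u\sigma_v}\le m_uS(x,v)+m_vS(x,u).
\end{equation}

Let $\av\cdot$ and $\av\cdot'$ be two ferromagnets, possibly with multi-spin terms, such that every coupling of the first is at least the corresponding coupling of the second. Put $d(A)=\av{\sigma_A}-\av{\sigma_A}'\ge0$. Ginibre's inequality says that $(\sigma_A-\sigma'_A)(1-\sigma_B\sigma'_B)$ has non-negative expectation under the product measure. Expanding gives an inequality of Lebowitz \cite{Leb}:
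\begin{equation}\label{eq:Leb}
d(A\triangle B)\av{\sigma_B}'\le d(A)+d(B).
\end{equation}

Let $\bP^{xy,uv}$ be the law of two independent random currents with source sets $\{x\}\triangle\{y\}$ and $\{u\}\triangle\{v\}$. Connections, and the cluster $K_x$ of a vertex $x$, refer to the sum of the two currents. The switching lemma gives the following identities, in which points may coincide \cite{Aiz,DC}:
\begin{gather}
\bP^{\emptyset,\emptyset}(x\lr y)=T(x,y)^2,\qquad T(x,y)\bP^{xy,\emptyset}(x\lr w)=T(x,w)T(w,y),\label{eq:switch}\\
\av{\sigma_x\sigma_y;\sigma_u\sigma_v}=T(x,u)T(v,y)+T(x,v)T(u,y)-2I,\label{eq:four}
\end{gather}
where $I=T(x,u)T(v,y)\bP^{xu,vy}(u\lr v)$. By \eqref{eq:four}, $I$ is a symmetric function of the four points. Hence
\begin{equation}\label{eq:min}
0\le I\le\min\{T(x,u)T(v,y),\,T(x,v)T(u,y)\},
\end{equation}
and therefore
\begin{equation}\label{eq:det}
|T(x,u)T(v,y)-T(x,v)T(u,y)|\le\av{\sigma_x\sigma_y;\sigma_u\sigma_v}\le T(x,u)T(v,y)+T(x,v)T(u,y).
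\end{equation}

A field $h$ amounts to a ghost vertex joined to every vertex with coupling $h$. Taking $y$ to be the ghost in \eqref{eq:det} gives
\begin{equation}\label{eq:deth}
|\av{\sigma_x\sigma_u}m_v-\av{\sigma_x\sigma_v}m_u|\le\av{\sigma_x;\sigma_u\sigma_v}.
\end{equation}

For $W\subset\Lambda$, let $Z_W(h)$ be the partition function on $W$ divided by $2^{|W|}$. Define
\[
\Psi_W=\log\frac{Z_W(h)}{Z_W(0)},\qquad\Phi_\Lambda(A)=\Psi_\Lambda-\Psi_{\Lambda\setminus A}.
\]
Since $\Psi_W$ is the integral over the field of the total magnetization, it is increasing in $W$ and in the couplings. Thus $\Phi_\Lambda$ is non-negative and increasing.

By the switching lemma, $S(x,y)$ is the normalized weight of pairs of currents with sources $(xy,\emptyset)$ in which $x$ is not connected to the ghost. We decompose according to the vertex set of $K_x$ and compare with the same decomposition in zero field. This gives
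\begin{equation}\label{eq:kill}
S(x,y)=T(x,y)\,\bE^{xy,\emptyset}\big[e^{-2\Phi_\Lambda(K_x)}\big]\le T(x,y),
\end{equation}
where the expectation is taken in zero field.

\subsection{The magnetization and the critical point}

We return to the infinite graph. Let $M(\beta,h)=\av{\sigma_o}_{\beta,h}$ and $S_{\beta,h}(x,y)=\av{\sigma_x;\sigma_y}_{\beta,h}$, and put $\chi_h(\beta)=\sum_xS_{\beta,h}(o,x)$. The function $M$ is increasing in both variables and concave in $h$, with $M\ge\tanh h$. The GHS inequality and Fatou's lemma give $\chi_h\le1/h$.

\begin{lemma}\label{lem:tangent}
For $h>0$ we have $\av\cdot^+_{\beta,h}=\av\cdot_{\beta,h}$, and $M(\beta,h+y)\le M(\beta,h)+y\chi_h(\beta)$ for all $y\ge0$.
\end{lemma}

\begin{proof}
Add a further field $b_x\ge0$ at each $x\in\Lambda$. Enlarging the volume, applying GHS, and passing to the limit gives
\[
\av{\sigma_o}_{\Lambda,\beta,h+b}\le M(\beta,h)+\sum_{x\in\Lambda}b_xS_{\beta,h}(o,x).
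\]
Taking $b\equiv y$ and $\Lambda\uparrow V$ proves the second claim. The choice $b_x=\beta\sum_{z\notin\Lambda}J_{xz}$ is the plus boundary condition, and then the sum tends to zero by dominated convergence. So the plus and free measures have the same one-point marginals. Being stochastically ordered, they are equal.
\end{proof}

The next lemma is a form of the extrapolation principle of \cite{ABF}.

\begin{lemma}\label{lem:extrap}
If $\delta\ge0$ and $h:=h'-|J|\delta M(\beta,h')\ge0$, then $M(\beta+\delta,h)\le M(\beta,h')$.
\end{lemma}

\begin{proof}
Put $M'=M(\beta,h')$. Follow the model on a finite set $\Lambda$ along the path $(\beta+t,h'-|J|M't)$ for $0\le t\le\delta$. Initially $\max_vm_v\le M'$. By \eqref{eq:GHS},
\[
\frac{dm_x}{dt}\le\sum_uS(x,u)\Big(\sum_vJ_{uv}m_v-|J|M'\Big)\le|\Lambda||J|\big(\max_vm_v-M'\big)_+.
\]
Gronwall's inequality shows that $\max_vm_v\le M'$ throughout.
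\end{proof}

We use the sharpness theorem in the form of \cite[Theorem 2.1]{DCT}, which holds on every transitive weighted graph:
\begin{equation}\label{eq:DCT}
\chi(\beta)<\infty\ \text{ for }\beta<\beta_c,\qquad m^+(\beta,0)\ge\sqrt{1-\beta_c^2/\beta^2}\ \text{ for }\beta>\beta_c.
\end{equation}

\begin{lemma}\label{lem:lip}
The functions $1/\chi(\beta)$ and $1/\|T_\beta\|$ are $|J|$-Lipschitz on $[0,\infty)$, where $1/\infty=0$. Moreover, $\chi(\beta)=\infty$ if and only if $\beta\ge\beta_c$.
\end{lemma}

\begin{proof}
In finite volume, \eqref{eq:det} gives $0\le\partial_\beta T\le TJT$ entrywise. So the reciprocals of the $\ell^\infty$ and $\ell^2$ operator norms of $T$ are $|J|$-Lipschitz. This property survives taking the infimum over volumes.

If $\chi(\beta)<\infty$, then $m^+(\beta,0)\le M(\beta,h)\le\chi(\beta)h$ for every $h>0$, so $\beta\le\beta_c$. The last claim follows from \eqref{eq:DCT} and the continuity of $1/\chi$.
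\end{proof}

\section{Bounds on the two-point function}\label{sec:two}

Throughout Sections~\ref{sec:two} and~\ref{sec:mag}, $G$ is nonamenable. Applying the definition of $\kappa$ to level sets gives
\begin{equation}\label{eq:sobolev}
\sum_{uv\in E}J_{uv}|f(u)-f(v)|\ge\kappa\sum_uf(u)\qquad\text{for non-negative }f\in\ell^1(V).
\end{equation}

\subsection{The susceptibility}

\begin{proof}[Proof of \eqref{eq:gamma}]
The lower bound follows from Lemma~\ref{lem:lip}. For the upper bound let $\beta_1<\beta_2<\beta_c$. We differentiate in finite volume, apply \eqref{eq:det}, integrate, and use Fatou's lemma. This gives
\begin{align*}
\chi(\beta_2)-\chi(\beta_1)&\ge\int_{\beta_1}^{\beta_2}\sum_{uv\in E}J_{uv}\sum_y\big|T_\beta(o,u)T_\beta(v,y)-T_\beta(o,v)T_\beta(u,y)\big|\,d\beta\\
&\ge\int_{\beta_1}^{\beta_2}\chi(\beta)\sum_{uv\in E}J_{uv}\big|T_\beta(o,u)-T_\beta(o,v)\big|\,d\beta\ \ge\ \kappa\int_{\beta_1}^{\beta_2}\chi(\beta)^2\,d\beta,
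\end{align*}
where the last step is \eqref{eq:sobolev}. Thus $(1/\chi)'\le-\kappa$ almost everywhere on $[0,\beta_c)$. It follows that $\beta_c<\infty$ and that $1/\chi(\beta)\ge\kappa(\beta_c-\beta)$.
\end{proof}

\subsection{Clusters of a single current}

Fix $\beta\in[\beta_c/2,\beta_c)$ and write $T=T_\beta$, $\chi=\chi(\beta)$ and $Z_W=Z_W(0)$. For $x\notin W$, the ratio
\[
\frac{Z_{W\cup\{x\}}}{Z_W}=\Big\langle\cosh\Big(\beta\sum_{y\in W}J_{xy}\sigma_y\Big)\Big\rangle_W
\]
lies in $[1,e^{\beta|J|}]$, and it is increasing in $W$ by the Griffiths inequalities. So $\log Z_W$ is supermodular. Consequently, for finite $A$ the decreasing limit $\zeta(A)=\lim_{\Lambda\uparrow V}Z_{\Lambda\setminus A}/Z_\Lambda$ exists, is automorphism-invariant, and satisfies
\begin{equation}\label{eq:super}
\zeta(A)\zeta(B)\le\zeta(A\cup B)\zeta(A\cap B),\qquad\zeta(A)\ge e^{-\beta|J||A|}.
\end{equation}

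A \textbf{piece} is a finite connected subgraph $H$ of $G$, possibly a single vertex, with each edge labelled odd or even. We also write $H$ for its vertex set. Its \textbf{sources} are the vertices incident to an odd number of odd edges. Let $\cH(x,y)$ be the set of pieces that contain $x$ and $y$ and have source set $\{x\}\triangle\{y\}$. Define
\[
w(H)=\prod_{e\text{ odd}}\sinh(\beta J_e)\prod_{e\text{ even}}\big(\cosh(\beta J_e)-1\big),\qquad\pi(H)=w(H)\zeta(H).
\]
For $H\subset\Lambda$, put $\pi_\Lambda(H)=w(H)Z_{\Lambda\setminus H}/Z_\Lambda$. Then $\pi_\Lambda(H)/T_\Lambda(x,y)$ is the probability that $H$ is the cluster of $x$, with its parities, in a single current on $\Lambda$ with sources $\{x\}\triangle\{y\}$.

\begin{lemma}\label{lem:pieces}
We have $\sum_{H\in\cH(x,y)}\pi(H)=T(x,y)$, and $\pi_\Lambda\to\pi$ in $\ell^1\big(\bigcup_y\cH(o,y)\big)$. Moreover,
\begin{gather}
\sum_{H\in\cH(x,y)}\pi(H)\one(z\in H)\le T(x,z)T(z,y),\label{eq:hit}\\
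\sum_{H_1\in\cH(x,u)}\ \sum_{H_2\in\cH(v,y)}\pi(H_1)\pi(H_2)\one(H_1\cap H_2\ne\emptyset)\le\sqrt{T(x,u)T(x,v)T(u,y)T(v,y)}.\label{eq:meet}
\end{gather}
\end{lemma}

\begin{proof}
The finite-volume forms of \eqref{eq:hit} and \eqref{eq:meet} follow from \eqref{eq:switch} and \eqref{eq:min} respectively, since a minimum is at most a geometric mean. They pass to the limit by Fatou's lemma.

Since $\sum_zT(x,z)T(z,y)<\infty$, the finite-volume form of \eqref{eq:hit} shows that the measures $\pi_\Lambda$ on $\cH(x,y)$ are tight. This identifies the total mass of $\pi$. Convergence in $\ell^1$ follows from Scheff\'e's lemma.
\end{proof}

Choose $a>0$ so small that $J^0=J\one(J\ge a)$ satisfies $\|J^0\|<|J^0|$. This is possible because $\|J^0\|\le\|J\|<|J|$. The edges with $J_e\ge a$ form a transitive graph $G^0$ of finite degree, which need not be connected. For the rest of this section, paths and distances are taken in $G^0$, and $v_j$ denotes the size of a ball of radius $j$.

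The matrix $P=J^0/|J^0|$ is symmetric and stochastic, with $\rho:=\|P\|<1$. We need the following version of Schramm's lemma (compare \cite{HutTrees}):
\begin{equation}\label{eq:schramm}
a_n:=\sum_xP^n(o,x)T(o,x)\le\rho^n.
\end{equation}
To prove it, note that $T(x,z)\ge T(x,y)T(y,z)$, so $a_n$ is supermultiplicative. Hence $a_n^i\le a_{ni}\le\rho^{ni}\chi$, and we let $i\to\infty$.

\subsection{Corridors}

Let $\nu_\ell(A)$ be the largest number of vertex-disjoint self-avoiding paths of length $\ell$ in $G^0$ with all their vertices in $A$.

\begin{prop}\label{prop:corridor}
For every $\eta\in(0,1)$ and $\ell\ge1$ there is $c=c(\eta,\ell)>0$ such that, for all $\beta<\beta_c$ sufficiently close to $\beta_c$,
\[
\|T\|\le\eta\chi\qquad\text{and}\qquad\sum_y\sum_{H\in\cH(o,y)}\pi(H)\one\big(\nu_\ell(H)\le c\chi\big)\le\eta\chi.
\]
\end{prop}

\begin{proof}
Let $j\ge\ell$ and $k\ge3j$ be integers to be chosen later. We write $C_k$ for constants that may depend on $j$ and $k$ but not on $\beta$.

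\medskip\noindent\textbf{The score of a piece.}
Let $X=(X_0,\dots,X_k)$ be a walk with transition matrix $P$, and let $L=(L_0,\dots,L_n)$ be its loop erasure. If $n\ge3j$, call $(L_j,\dots,L_{n-j})$ the \emph{core} of $X$. For a path $\gamma$, let
\[
q_0(\gamma)=\sum_{u\in V}\bP_u(X\text{ has core }\gamma),\qquad q(\gamma)=q_0(\gamma)+q_0(\gamma\text{ reversed}).
\]
Let $Q(u,v)$ be the sum of $q(\gamma)$ over paths from $u$ to $v$. The ends of the core lie within distance $j$ of $X_0$ and $X_k$. Therefore
\begin{equation}\label{eq:Q}
q(\gamma)\le2v_j,\qquad\|Q\|\le2v_j^2\rho^k.
\end{equation}

A path $\gamma$ from $u$ to $v$ with $q(\gamma)>0$ is a \emph{corridor} of $H\in\cH(x,y)$ if $H$ is the union of
\begin{itemize}
\item the path $\gamma$, with all its edges odd, and
\item two pieces $H'\in\cH(x,u)$ and $H''\in\cH(v,y)$,
\end{itemize}
where $H'$, $H''$ and the interior of $\gamma$ are pairwise vertex-disjoint. The \emph{sides} $H'$ and $H''$ are determined by $H$ and $\gamma$. Define the \emph{score}
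\[
Y(H)=\sum_{\gamma\text{ a corridor of }H}q(\gamma)\frac{\pi(H')\pi(H'')}{\pi(H)}.
\]
The score is automorphism-invariant and is unchanged when $x$ and $y$ are exchanged. The summand equals $q(\gamma)\zeta(H')\zeta(H'')/(w(\gamma)\zeta(H))$, which is at most $C_k$ by \eqref{eq:super}. Directly from the definition,
\begin{equation}\label{eq:first}
\sum_{H\in\cH(x,y)}\pi(H)Y(H)\le(TQT)(x,y).
\end{equation}

For $s>0$, let
\[
b(s)=\sum_y\sum_{H\in\cH(o,y)}\pi(H)\one(Y(H)\le s).
\]
The part of $T$ coming from pieces of score at most $s$ is a symmetric non-negative matrix with all row sums equal to $b(s)$. Its norm is therefore at most $b(s)$. By \eqref{eq:first}, the rest of $T$ is entrywise at most $TQT/s$. Since $\|T\|\le\chi$, we obtain
\begin{equation}\label{eq:split}
\|T\|\le b(s)+2v_j^2\rho^k\chi^2/s.
\end{equation}
We bound $b(s)$ by joining two pieces of small score to make a third.

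\medskip\noindent\textbf{Most triples can be joined.}
Consider triples $(H_1,X,H_2)$ with $H_1\in\cH(o,X_0)$ and $H_2\in\cH(X_k,y)$, where $X_0$ and $y$ range over $V$. Give such a triple mass $\pi(H_1)\bP_{X_0}(X)\pi(H_2)$. The total mass is $\chi^2$, and the triples with $Y(H_1),Y(H_2)\le s$ have mass $b(s)^2$. Call a triple \emph{joinable} if
\begin{enumerate}
\item[(i)] $H_1$ and $H_2$ are vertex-disjoint;
\item[(ii)] $X_i\notin H_1$ and $X_{k-i}\notin H_2$ for all $j<i\le k$;
\item[(iii)] $X_0$ and $X_k$ are at distance at least $3j$.
\end{enumerate}
By \eqref{eq:meet} and Cauchy--Schwarz in $y$, the mass on which (i) fails is at most
\[
\chi\sum_{u,v}\sqrt{T(o,u)}\,P^k(u,v)\sqrt{T(o,v)}\le\rho^k\chi^2.
\]
By \eqref{eq:hit} and the symmetry of $P$, each of the events $X_i\in H_1$ and $X_{k-i}\in H_2$ has mass at most $a_i\chi^2$. Condition (iii) fails on mass at most $v_{3j}\rho^k\chi^2$. Using \eqref{eq:schramm}, the triples that are not joinable have mass at most $\xi\chi^2$, where
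\[
\xi=(1+v_{3j})\rho^k+\frac{2\rho^j}{1-\rho}.
\]

Take a joinable triple. To \emph{add} a path to a piece means to include its vertices and edges, labelling new edges odd and reversing the labels of edges already present. Let $H$ be obtained by adding $L$ to $H_1\cup H_2$.

The vertices of $L$ occur along $X$ in order. So (ii) implies that $H_1$ meets $L$ only in $\{L_0,\dots,L_j\}$, and that $H_2$ meets $L$ only in $\{L_{n-j},\dots,L_n\}$. By (iii) we have $n\ge3j$. Hence $H\in\cH(o,y)$, and the core of $X$ is a corridor of $H$. Its sides $H_1^+$ and $H_2^+$ are obtained by adding the first $j$ edges of $L$ to $H_1$ and the last $j$ edges to $H_2$.

\medskip\noindent\textbf{The score is subadditive.}
We claim that
\begin{equation}\label{eq:subadd}
Y(H)\le Y(H_1)+Y(H_2)+C_k.
\end{equation}
The corridors of $H$ that share a vertex with $L$ contribute at most $C_k$ in total. Any other corridor $\gamma$ lies in $H_1$ or in $H_2$, and by symmetry we may suppose it lies in $H_1$. Let $H'\ni o$ and $H''\ni y$ be its sides in $H$.

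The connected set $L\cup H_2$ avoids $\gamma$ and contains $y$, so it lies in $H''$. Thus $H'$ is part of $H_1$, with the same labels. Let $F$ be the restriction of $H_1$ to the vertex set $H_1\cap H''$. Every edge of $H_1$ is present in $H$, so $\gamma$ is the only link in $H_1$ between $H'$ and $F$. Since $H_1$ is connected, so is $F$. Counting sources shows that $\gamma$ is a corridor of $H_1$ with sides $H'$ and $F$.

As vertex sets, $H_1\cup H''=H$ and $H_1\cap H''=F$. So \eqref{eq:super} gives
\[
\frac{\zeta(H'')}{\zeta(H)}\le\frac{\zeta(F)}{\zeta(H_1)}.
\]
The contribution of $\gamma$ to $Y(H)$ is therefore at most its contribution to $Y(H_1)$. This proves \eqref{eq:subadd}.

\medskip\noindent\textbf{Conclusion.}
For fixed $X$, each map $H_i\mapsto H_i^+$ is at most $2^j$-to-one. Also, \eqref{eq:super} gives $\pi(H_i^+)\ge\lambda^j\pi(H_i)$, where $\lambda=e^{-\beta_c|J|}\tanh(\beta_ca/4)$. Put $D_j=(2/\lambda)^{2j}$, which does not depend on $k$.

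The total weight of the walks with a given core $\gamma$ is at most $q(\gamma)$. Summing over joinable triples with $Y(H_1),Y(H_2)\le s$ and using \eqref{eq:subadd}, we get
\begin{equation}\label{eq:b}
b(s)^2-\xi\chi^2\le D_j\sum_y\sum_{H\in\cH(o,y)}\pi(H)Y(H)\one\big(Y(H)\le2s+C_k\big)\le D_j(2s+C_k)\chi.
\end{equation}

Let $\tau=\eta^2/16$ and $s=\tau\chi/D_j$. Choose first $j$ and then $k$ so large that $\xi\le\tau$ and $2v_j^2D_j\rho^k\le\tau^2$. Since $\chi\to\infty$ as $\beta\uparrow\beta_c$, \eqref{eq:b} gives $b(s)\le2\sqrt\tau\,\chi=\eta\chi/2$ for $\beta$ close to $\beta_c$. Then \eqref{eq:split} gives $\|T\|\le(\eta/2+\tau)\chi\le\eta\chi$.

Finally, every corridor of $H$ has length between $\ell$ and $k$. It must therefore meet a maximal family of disjoint paths of length $\ell$ in $H$. It follows that $Y(H)\le C_k\nu_\ell(H)$, which gives the second claim with $c=\tau/(D_jC_k)$.
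\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:L2}]
Suppose that $\|T_{\beta_c}\|=\infty$. Then Lemma~\ref{lem:lip} and \eqref{eq:gamma} give
\[
\|T_\beta\|\ge\frac1{|J|(\beta_c-\beta)}\ge\frac\kappa{|J|}\chi(\beta)\qquad\text{for all }\beta<\beta_c,
\]
contradicting Proposition~\ref{prop:corridor}. So $\|T_{\beta_c}\|<\infty$. By Lemma~\ref{lem:lip}, $\|T_\beta\|$ is also finite for $\beta$ slightly larger than $\beta_c$.
\end{proof}

\section{Analysis of the magnetization}\label{sec:mag}

The bubble condition is the hypothesis under which the exponent $1/3$ was obtained on $\mathbb Z^d$ in \cite{AF}. We give a different derivation, which uses neither periodic boundary conditions nor unimodularity. Write $N=\|T_{\beta_c}\|$.

\subsection{The cost of a cluster in a field}

\begin{lemma}\label{lem:cost}
There are $\ell\ge1$ and $c_0>0$ such that for all $\beta\in[\beta_c/2,\beta_c]$, all $h\in(0,1]$ and all finite $A\subset V$,
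\[
\liminf_{\Lambda\uparrow V}\Phi_\Lambda(A)\ge c_0M(\beta,h)^2\,\nu_\ell(A).
\]
\end{lemma}

\begin{proof}
Write $M=M(\beta,h)$ and $T=T_\beta$. Consider any model on a finite subset $\Lambda$ of $V$ with couplings at most $\beta J$. Its magnetizations in field $h$ are at most $M$, and its zero-field two-point function $\tilde T$ is at most $T$. Put $d(B)=\av{\sigma_B}_h-\av{\sigma_B}_0$. By \eqref{eq:kill},
\[
d(uv)=m_um_v+S(u,v)-\tilde T(u,v)\le M^2.
\]

The derivative of $\Psi_\Lambda$ in the coupling of an edge $e$ is $d(e)$. Turning off the edges that touch a set $K$ therefore shows that, in any such model,
\[
\Phi_\Lambda(K)\le\beta|J|M^2|K|+|K|\log\cosh h\le(1+\beta_c|J|)M^2|K|.
\]
Here we used $\log\cosh h\le\tanh^2h$ for $h\le1$. Substituting into \eqref{eq:kill}, and using $1-e^{-x}\le x$ and \eqref{eq:switch}, gives
\begin{equation}\label{eq:far}
d(uv)\ge m_um_v-C_1M^2\,T^2(u,v),\qquad C_1=2(1+\beta_c|J|),
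\end{equation}
where $T^2$ is the matrix square.

Choose $\ell$ so that $C_1N^2/\sqrt{\ell+1}\le1/8$. The rows of $T^2$ have $\ell^2$ norm at most $N^2$. So any self-avoiding path of length $\ell$ starting at $u$ contains a vertex $v$ with $C_1T^2(u,v)\le1/8$.

Now take $\nu=\nu_\ell(A)$ disjoint paths of length $\ell$ in $A$, with total vertex set $U$ and edge set $F$. Let
\[
\delta=\min\Big\{\frac12,\ \frac1{8\beta_c|J|N(\ell+1)}\Big\}.
\]
For $0\le t\le\delta$, multiply the couplings of the edges in $F$ by $1-t$, and denote the resulting quantities by $m^t$ and $d^t$. Since $\Psi$ is monotone in the couplings and in the vertex set,
\begin{equation}\label{eq:weaken}
\Phi_\Lambda(A)\ge\int_0^\delta\sum_{e\in F}\beta J_e\,d^t(e)\,dt.
\end{equation}

Take $\Lambda$ so large that $m^0_x\ge3M/4$ for all $x\in U$. By \eqref{eq:GHS} and \eqref{eq:kill},
\[
m^t_x\ge m^0_x-\delta\beta|J|M\,(T\one_U)(x).
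\]
We have $\sum_{x\in U}(T\one_U)(x)\le N(\ell+1)\nu$. By Markov's inequality, at most $\nu/2$ vertices of $U$ have $m_x^\delta<M/2$. So at least $\nu/2$ of the paths satisfy $m^t_x\ge M/2$ at all their vertices, for all $t\le\delta$.

By \eqref{eq:far}, each of these paths contains vertices $u,v$ with $d^t(uv)\ge M^2/8$. Each edge $e\in F$ has zero-field correlation at least $\theta:=\tanh(\beta_ca/4)$. Applying \eqref{eq:Leb} successively along the path, with $B$ an edge, gives
\[
d^t(uv)\le\theta^{-\ell}\sum_{e\text{ in the path}}d^t(e).
\]
Substituting into \eqref{eq:weaken} proves the lemma with $c_0=\delta\beta_ca\theta^\ell/32$.
\end{proof}

\subsection{The magnetization near the critical point}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eta=\kappa/(8|J|)$. Take $\ell$ and $c_0$ from Lemma~\ref{lem:cost}, and $c=c(\eta,\ell)$ from Proposition~\ref{prop:corridor}. Let $\beta=\beta_c-\eps$ with $\eps$ small, and let $0<h\le1$.

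The cluster $K_o$ in \eqref{eq:kill} contains the cluster of $o$ in the first current, and $\Phi_\Lambda$ is increasing. Hence
\[
\partial_h\av{\sigma_o}_{\Lambda,\beta,h}\le\sum_y\sum_{H\in\cH(o,y)}\pi_\Lambda(H)e^{-2\Phi_\Lambda(H)}.
\]
Lemmas~\ref{lem:pieces} and~\ref{lem:cost} and Proposition~\ref{prop:corridor} now give
\[
\limsup_{\Lambda\uparrow V}\partial_h\av{\sigma_o}_{\Lambda,\beta,h}\le\eta\chi+\chi\exp\big[-2c_0c\,M(\beta,h)^2\chi\big].
\]
The right side is at most $2\eta\chi$ once $M(\beta,h)^2\chi$ exceeds a constant. The finite-volume derivatives are bounded by $\chi$, so we may integrate in $h$. Using both bounds in \eqref{eq:gamma}, we get
\begin{equation}\label{eq:sublinear}
M(\beta_c-\eps,h)\le C_2\sqrt\eps+\frac h{4|J|\eps}\qquad(0\le h\le1).
\end{equation}

Take $h'=(4|J|C_2+2)\eps^{3/2}$. By \eqref{eq:sublinear}, $h'-2|J|\eps M(\beta_c-\eps,h')\ge\eps^{3/2}$. So Lemma~\ref{lem:extrap} with $\delta=2\eps$ gives
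\begin{equation}\label{eq:upper}
M(\beta_c+\eps,\eps^{3/2})\le M(\beta_c-\eps,h')\le C_3\sqrt\eps.
\end{equation}

For the reverse inequality, take $h'=\eps^{3/2}$ instead. Either $M(\beta_c-\eps,h')\ge\sqrt\eps/(2|J|)$, or Lemma~\ref{lem:extrap} applies with $\delta=2\eps$ and some $h>0$. In the second case $M(\beta_c-\eps,h')\ge m^+(\beta_c+\eps,0)$. By \eqref{eq:DCT}, in both cases
\begin{equation}\label{eq:lower}
M(\beta_c-\eps,\eps^{3/2})\ge c_3\sqrt\eps.
\end{equation}
Both \eqref{eq:upper} and \eqref{eq:lower} hold for all $\eps\le\eps_0$, for some $\eps_0>0$.

Monotonicity and \eqref{eq:upper} give
\[
m^+(\beta,h)\le C\big((\beta-\beta_c)_+^{1/2}+h^{1/3}\big)\qquad\text{for all }\beta,h\ge0,
\]
the bound being trivial away from the critical point. For $\beta<\beta_c$ we also have $m^+(\beta,h)\le\chi(\beta)h\le h/(\kappa(\beta_c-\beta))$. These two estimates prove the upper bound.

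In the lower bound, the term $(\beta-\beta_c)_+^{1/2}$ is supplied by \eqref{eq:DCT}. For the other term there are three cases.
\begin{itemize}
\item If $h^{2/3}\ge\eps_0$ or $\beta\le\beta_c-\eps_0$, it suffices to use $M\ge\tanh h$.
\item Otherwise, if $\beta\ge\beta_c-h^{2/3}$, then \eqref{eq:lower} gives $M\ge c_3h^{1/3}$.
\item In the remaining case $\beta=\beta_c-\eps$ with $h<\eps^{3/2}$. Concavity and \eqref{eq:lower} give $M\ge c_3h/\eps$.\qedhere
\end{itemize}
\end{proof}

\subsection{H\"older continuity of the plus measure}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
Fix $h>0$ and write $F(\beta)=M(\beta,h)$. In infinite volume, the left side of \eqref{eq:deth} with $x=o$ equals $F(\beta)|S_{\beta,h}(o,u)-S_{\beta,h}(o,v)|$. Arguing as in the proof of \eqref{eq:gamma}, we obtain
\begin{equation}\label{eq:burgers}
F(\beta_2)-F(\beta_1)\ge\kappa\int_{\beta_1}^{\beta_2}F(\beta)\chi_h(\beta)\,d\beta\qquad(\beta_1<\beta_2).
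\end{equation}

\medskip\noindent\textbf{Increments of $F$.}
For $\beta<b$, use the intermediate value theorem to choose $y>0$ with $y=|J|(b-\beta)M(\beta,h+y)$. Lemma~\ref{lem:extrap} gives $M(\beta,h+y)\ge F(b)$. Lemma~\ref{lem:tangent} then gives
\[
\chi_h(\beta)\ge\frac{M(\beta,h+y)-F(\beta)}y\ge\frac{1-F(\beta)/F(b)}{|J|(b-\beta)}.
\]
By \eqref{eq:burgers}, the non-increasing function $R(\beta)=F(b)/F(\beta)-1$ therefore satisfies $R'\le-\alpha R/(b-\beta)$ almost everywhere on $(0,b)$. Integrating,
\begin{equation}\label{eq:logistic}
F(b)-F(\beta)\le R(\beta)\le\frac1{F(\beta_0)}\Big(\frac{b-\beta}{b-\beta_0}\Big)^\alpha\qquad(\beta_0\le\beta<b).
\end{equation}

\medskip\noindent\textbf{Increments in the field.}
Let $0<y\le1$ and $\delta=y/(\kappa F(\beta))$. For $\beta'\in[\beta,\beta+\delta]$, Lemma~\ref{lem:tangent} and monotonicity give $y\chi_h(\beta')\ge M(\beta,h+y)-F(\beta+\delta)$. Inserting this in \eqref{eq:burgers} yields
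\begin{equation}\label{eq:convert}
M(\beta,h+y)-M(\beta,h)\le2\big(F(\beta+\delta)-F(\beta)\big).
\end{equation}

Put $t=y^{2\alpha/5}$. If $\beta\ge\beta_c+2t$, apply \eqref{eq:logistic} with $\beta_0=\beta_c+t$ and $b=\beta+\delta$. By \eqref{eq:DCT} we have $F(\beta_0)\ge c\sqrt t$. Since $\alpha\le1$, the right side of \eqref{eq:convert} is at most
\[
Ct^{-1/2}(yt^{-3/2})^\alpha\le Ct^{-2}y^\alpha=Cy^{\alpha/5}.
\]
If $\beta<\beta_c+2t$, concavity and Theorem~\ref{thm:main} bound the left side of \eqref{eq:convert} by $M(\beta,y)\le C(\sqrt t+y^{1/3})\le Cy^{\alpha/5}$.

These bounds are uniform in $h>0$. They extend to $h=0$ for the plus measure, which is right-continuous in $h$. Plus measures are stochastically increasing in $h$, so a monotone coupling gives
\begin{equation}\label{eq:hmod}
0\le\av{\sigma_A}^+_{\beta,h+y}-\av{\sigma_A}^+_{\beta,h}\le C|A|y^{\alpha/5}\qquad(\beta,h,y\ge0).
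\end{equation}

\medskip\noindent\textbf{Increments in the temperature.}
In finite volume, perturb the interaction by an infinitesimal positive multiple of $\sigma_A$, and apply \eqref{eq:Leb} to the sets $\{u\}$ and $\{v\}$. This gives
\[
m_v\av{\sigma_A;\sigma_u\sigma_v}\le\av{\sigma_A;\sigma_u}+\av{\sigma_A;\sigma_v}.
\]
Summing over edges shows that $\partial_\beta\av{\sigma_A}\le|J|(\tanh h)^{-1}\partial_h\av{\sigma_A}$. Hence, for $0<\delta\le1$, Lemma~\ref{lem:tangent} gives
\[
\av{\sigma_A}^+_{\beta,h}\le\av{\sigma_A}^+_{\beta+\delta,h}\le\av{\sigma_A}_{\beta+\delta,h+\sqrt\delta}\le\av{\sigma_A}_{\beta,h+C\sqrt\delta}=\av{\sigma_A}^+_{\beta,h+C\sqrt\delta}.
\]
The theorem follows from \eqref{eq:hmod}.
\end{proof}

\section{Amenable graphs}

We now prove Theorem~\ref{thm:growth}. By Theorem~\ref{thm:main} we may assume that $G$ is amenable, and hence unimodular \cite[Chapter 8]{LP}. We use two known results.

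The first is the criterion of \cite{ADS}; see also \cite{Rao} and \cite[Section 1.2]{Hut} for general amenable transitive graphs. If $m^+(\beta_c,0)>0$, then the critical free FK-Ising model has an infinite cluster. That cluster is unique by the Burton--Keane theorem, so the FKG inequality gives
\begin{equation}\label{eq:LRO}
\inf_{x,y}T_{\beta_c}(x,y)>0.
\end{equation}

The second is the two-ghost inequality \cite[Corollary 3.2]{Hut}. Consider an invariant percolation on a unimodular, locally finite, transitive weighted graph. Suppose that all clusters are finite and that, given an invariant environment, the edges are independent and each is open with probability at least $p>0$. Then, for every edge $uv$,
\begin{equation}\label{eq:twoghost}
\bP\big(u\nlr v,\ |K_u|\ge t,\ |K_v|\ge t\big)\le C(p)\,t^{-1/2}\qquad(t>0).
\end{equation}

This applies, uniformly in $\beta\in[\beta_c/2,\beta_c)$, to the sum of two independent infinite-volume free sourceless currents. Indeed, given their parities, the edges are independent and open with probability at least $1-1/\cosh(\beta J_e)$ \cite[Section 4.1]{Hut}. The clusters are finite by \eqref{eq:switch} and \eqref{eq:DCT}.

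\begin{lemma}\label{lem:grad}
Let $\beta\in[\beta_c/2,\beta_c)$. Let $\mu,\mu'$ be finitely supported probability measures on $V$ with all atoms at most $1/n$, and put $f=T_\beta\mu$ and $g=T_\beta\mu'$. Then for every edge $uv$,
\[
|f(u)g(v)-f(v)g(u)|\le Cn^{-1/8}.
\]
\end{lemma}

\begin{proof}
We first work in finite volume. Let $T_{K^c}$ be the two-point function with the vertex set $K$ deleted, taken to be zero if either argument is in $K$. By \eqref{eq:min},
\[
T(x,u)T(v,y)-T(x,v)T(u,y)\le W:=T(x,u)T(v,y)\bP^{xu,vy}(u\nlr v).
\]
Decomposing according to $K_u$ gives $W=T(x,u)\bE^{xu,\emptyset}[T_{K_u^c}(v,y)]$. We apply Cauchy--Schwarz and \eqref{eq:switch}, and then decompose according to $K_v$ instead:
\begin{align*}
W^2&\le T(x,u)\bE^{xu,\emptyset}\big[T_{K_u^c}(v,y)^2\big]=T(x,u)\bP^{xu,\emptyset}(v\lr y,\ u\nlr v)\\
&=\bE^{\emptyset,\emptyset}\big[\one(y\in K_v)\,T_{K_v^c}(x,u)\big].
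\end{align*}
A second application of Cauchy--Schwarz and \eqref{eq:switch} gives
\[
W^4\le\bP^{\emptyset,\emptyset}(x\in K_u,\ y\in K_v,\ u\nlr v).
\]

We may pass to infinite volume, because $\sum_zT_\beta(o,z)^2<\infty$ makes the clusters tight. Averaging over $x\sim\mu$ and $y\sim\mu'$, and using Jensen's inequality and \eqref{eq:twoghost}, we get
\[
\big(f(u)g(v)-f(v)g(u)\big)_+^4\le\bE^{\emptyset,\emptyset}\Big[\one(u\nlr v)\min\Big\{1,\frac{|K_u|}n,\frac{|K_v|}n\Big\}\Big]\le\int_0^1\frac{C\,dt}{\sqrt{tn}}.
\]
Exchanging $u$ and $v$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Suppose for a contradiction that the infimum $m$ in \eqref{eq:LRO} is positive. Let $r_0$ be a large integer, chosen below, and let $r_i=2^ir_0$. Since $T_\beta\uparrow T_{\beta_c}$ pointwise, there is $\beta\in[\beta_c/2,\beta_c)$ such that $T_\beta(x,y)\ge m/2$ whenever $d(x,y)\le4r_0$. All expectations below are at $(\beta,0)$, and $\|\cdot\|_2$ is the $L^2$ norm of a random variable.

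Let $X^0_x$ be the average of $\sigma$ over $B(x,r_0)$, and let $X^{i+1}_x$ be the average of $X^i$ over $B(x,r_{i+1})$. Averaging over balls is doubly stochastic. So $X^i_x=\sum_z\mu^i_x(z)\sigma_z$, where $\mu_x^i$ is a probability measure supported in $B(x,2r_i)$ with atoms at most $1/|B(o,r_i)|$. We prove by induction on $i$ that
\begin{equation}\label{eq:ind}
\av{\sigma_uX^i_y}\ge m/4\qquad\text{whenever }d(u,y)\le3r_i.
\end{equation}
For $i=0$ this holds, even with $m/2$, by the choice of $\beta$.

Assume \eqref{eq:ind} at level $i$, and let $d(x,y)\le r_i$. Put $f(u)=\av{\sigma_uX^i_x}$ and $g(u)=\av{\sigma_uX^i_y}$. On $B(y,3r_i)$ we have $g\ge m/4$. By Lemma~\ref{lem:grad}, $f/g$ changes by at most $Cr_i^{-9/8}$ across each edge of this ball. Constants may now depend on $m$, but not on $r_0$ or $\beta$.

Hence $|f-\lambda g|\le Cr_i^{-1/8}$ on the ball, where $\lambda=f(y)/g(y)\in[0,4/m]$. The ball contains the supports of $\mu^i_x$ and $\mu^i_y$, so
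\[
\|X^i_x-\lambda X^i_y\|_2^2=\sum_u\big(\mu^i_x(u)-\lambda\mu^i_y(u)\big)\big(f(u)-\lambda g(u)\big)\le Cr_i^{-1/8}.
\]
By transitivity $\|X^i_x\|_2=\|X^i_y\|_2$, and therefore
\[
\|X^i_x-X^i_y\|_2\le2\|X^i_x-\lambda X^i_y\|_2\le\eps_i:=C'r_i^{-1/16}.
\]

The triangle inequality gives $\|X^{i+1}_y-X^i_y\|_2\le2\eps_i$, and $\|X^{i+1}_y-X^i_u\|_2\le8\eps_i$ whenever $d(u,y)\le3r_{i+1}$. The same estimates hold at all earlier levels. Thus, for such $u$ and $y$,
\[
\av{\sigma_uX^{i+1}_y}\ge\av{\sigma_uX^0_u}-8\sum_{l\le i}\eps_l\ge m/2-8\sum_{l\ge0}\eps_l.
\]
Choosing $r_0$ so that $8\sum_l\eps_l\le m/4$ completes the induction.

On the other hand, $\av{\sigma_oX^i_o}\le\chi(\beta)/|B(o,r_i)|$, which tends to zero because $\beta<\beta_c$. This contradicts \eqref{eq:ind}.
\end{proof}

\section{Closing remarks and open problems}

The exponents in Theorems~\ref{thm:simple} and~\ref{thm:main} are exact, but the exponent in Theorem~\ref{thm:holder} is surely not. In particular, we have not shown that the truncated susceptibility of the plus measure is finite at every $\beta>\beta_c$. The conjecture of \cite{Hut} that $m^+$ is smooth away from $(\beta_c,0)$ is not settled here.

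Theorem~\ref{thm:growth} leaves open the continuity of the transition on general transitive graphs of polynomial growth of dimension between two and eight. The number nine comes from the exponent $1/8$ in Lemma~\ref{lem:grad}, which is the exponent $1/2$ of the two-ghost inequality halved by each of two uses of Cauchy--Schwarz. If that lemma held with an exponent $p$, the same proof would give continuity in every dimension greater than $1/p$.

\end{document}
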